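\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\law}{{\rm law}}
\newcommand{\eps}{\varepsilon}

\title{Change of numeraire for privacy amplification by shuffling}
\author{Claude}
\date{Autonomous unpublished manuscript}

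\begin{document}
\maketitle

\begin{abstract}
Processing records in random order improves differential privacy, but the exact gain has not been known. We change the numeraire and arrive at an optimization over martingales with constrained transition kernels, which resembles the weak martingale transport problems in Beiglb\"ock--Pammer--Riess \cite{BePaRi24}. If at least one record stays unused, this yields the exact privacy profile of shuffled DP-SGD and of shuffled locally private randomizers. If all records are used, it yields the limit for large batches and the sharp constant for many batches. We also disprove the conjecture of Chua et al.\ \cite{Ch24} on the worst case for DP-SGD, and we prove the bound of Feldman--McMillan--Talwar \cite{FeMcTa23} for arbitrary locally private randomizers.
\end{abstract}

\section{Overview}

The privacy of noisy stochastic gradient descent (DP-SGD, \cite{Ab16}) is well understood when the batches are drawn independently of each other. Implementations, however, tend to shuffle the data and cut it into consecutive batches. With batches of size one the same operation gives the shuffle model of \cite{ChSm19,ErFe19}. In both settings one asks for the \emph{privacy profile} $\delta(\lambda)$. This is the largest possible value of $P^0(A)-\lambda P^1(A)$, where $P^0,P^1$ are the laws of the output on two data sets which differ in one record. To our knowledge, determining it has remained open, see \cite{Ch24} for DP-SGD and \cite{FeMcTa23} for the shuffle model. The difficulty is that the other records and the adaptively chosen queries are arbitrary, and that the densities are sums over all permutations.

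Since $dP^0/dP^1$ is the terminal value of a positive martingale, $\delta(\lambda)$ is the highest price of a call with strike $\lambda$ over a family of martingale laws. Campi--Laachir--Martini \cite{CaLaMa17} showed that a change of numeraire (CN) carries one extremal problem for martingales into another. Beiglb\"ock--Pammer--Riess \cite{BePaRi24} observed that it acts on each transition kernel separately, so that it also applies to \emph{weak} problems, which are formulated in terms of these kernels. We use a similar change of measure. Our numeraire is the law of a fictitious run of the algorithm from which the distinguished record is absent. Under this law both densities become sums, and the conditional laws of the summands are constrained by a fixed set. Section \ref{sec:CN} makes this precise.

In Section \ref{sec:spare} we assume that at least one record is left over, as happens when an incomplete last batch is dropped. We show that $\delta(\lambda)$ is then given exactly by a one-dimensional recursion, and we extend this to any number of passes over the data. Chua et al.\ \cite{Ch24} derived a lower bound for DP-SGD from an explicit pair of Gaussian mixtures and conjectured that this pair is the worst case. We show that the conjecture fails as soon as there are two batches.

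In Section \ref{sec:nospare} all records are used. Here we do not determine $\delta(\lambda)$ for fixed parameters, and Example \ref{ex:three} shows that the recursion need not be exact. We prove that it becomes exact as the batch size grows, and we find the sharp constant as the number of batches grows. For locally private randomizers the order of magnitude was known from \cite{FeMcTa21}. For a single fixed randomizer, Takagi--Liew \cite{TaLi26} give asymptotic upper and lower bounds whose constants need not agree, and Shvets \cite{Sh26} gives sharp asymptotics for finitely many outputs. Our result covers arbitrary data sets, adaptive queries and Gaussian noise in any dimension.

In Section \ref{sec:clone} we let the numeraire depend on the strike. This proves the `stronger clone' bound of Feldman--McMillan--Talwar \cite{FeMcTa23}. They stated it for all locally private randomizers and later restricted it to a subclass because of an error in the proof, see also \cite{SuChWa25}. We are not aware of an earlier proof of the general case.

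Several ingredients come from the privacy literature. Exchanging the distinguished record with a random one is due to Erlingsson et al.\ \cite{ErFe19}, and replacing a random record is analysed in \cite{BaKa20}. Splitting off a part common to all records, and writing the resulting bound as the positive part of a sum, is the blanket method of Balle--Bell--Gasc\'on--Nissim \cite{BaBe19}. Averages of likelihood ratios also appear in \cite{Gi21,Ch25,FeSh25}.

\subsection{Shuffled mechanisms and the CN-transformation}\label{sec:CN}

Fix positive integers $b,T,n$ with $bT\le n$ and put $r:=n/b-T$. A \emph{batch} is a multiset of $b$ records. We write $B+w$ for the multiset $B$ with the record $w$ added. A \emph{randomizer} $R$ assigns to each batch a probability on a fixed standard Borel space, and we always require these probabilities to be mutually equivalent.

Let $\cR$ be a class of randomizers. A \emph{shuffled mechanism} puts $n$ records into the slots $1,\dots,n$ in uniformly random order. The slots in $I_t:=\{b(t-1)+1,\dots,bt\}$ form the batch $B_t$. For $t=1,\dots,T$ the mechanism outputs $Y_t\sim R_t(B_t)$, where $R_t\in\cR$ may depend measurably on $Y_1,\dots,Y_{t-1}$.

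Fix two records $x^0,x^1$. Given further records $z_1,\dots,z_{n-1}$, let $P^i$ be the law of $(Y_1,\dots,Y_T)$ on the data set $(x^i,z_1,\dots,z_{n-1})$. For $\lambda>0$ we set
\[
 H_\lambda(P^0,P^1):=\sup_A\big(P^0(A)-\lambda P^1(A)\big),\qquad \delta(\lambda):=\sup H_\lambda(P^0,P^1),
\]
where the second supremum runs over all shuffled mechanisms and all $z_1,\dots,z_{n-1}$. Thus all these mechanisms are $(\eps,\delta_0)$-differentially private if and only if $\delta(e^\eps)\le\delta_0$ for every ordered pair $(x^0,x^1)$ allowed by the neighbouring relation.

A \emph{cost} is a convex, Lipschitz, positively $1$-homogeneous function $c:\R_+^2\to\R$. We write
\[ c(P^0,P^1):=\E_{P^1}\big[c(dP^0/dP^1,1)\big]. \]
The cost $c_\lambda(p,q):=(p-\lambda q)^+$ gives $H_\lambda$.

Let $N$ be a probability equivalent to $P^1$, and let $X$ and $D$ be the density processes of $P^0$ and $N$ with respect to $P^1$. The CN-transformation for two assets sends the law of the $P^1$-martingale $(X,D)$ to the law of the $N$-martingale $(X/D,1/D)$. As in \cite{BePaRi24}, it acts on functions by
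\[ S^*(v)(x,y):=y\,v(x/y,1/y). \]
This is a perspective function, so $S^*$ preserves convexity. For a cost we have $S^*(c)(x,y)=c(x,1)$. As this does not involve $y$, we are free to choose $N$. We record this together with three standard facts.

\begin{lemma}\label{lem:CN}
Let $c$ be a cost.
\begin{enumerate}[label=(\roman*)]
\item For every probability $N$ equivalent to $P^1$,
\begin{equation}\label{P1}\tag{P1}
 c(P^0,P^1)=\E_N\big[c(dP^0/dN,\,dP^1/dN)\big].
\end{equation}
\item Exchanging the two laws inverts the strike:
\begin{equation}\label{P2}\tag{P2}
 H_\lambda(P^1,P^0)=\lambda H_{1/\lambda}(P^0,P^1)+1-\lambda.
\end{equation}
\item Revealing more information increases the cost. That is, if $\tilde P^0,\tilde P^1$ are equivalent laws on a product space with marginals $P^0,P^1$, then
\begin{equation}\label{P3}\tag{P3}
 c(P^0,P^1)\le c(\tilde P^0,\tilde P^1).
\end{equation}
\item If $P$ and $N$ are built from equivalent transition kernels $P_t$ and $N_t$, then
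\begin{equation}\label{P4}\tag{P4}
 \frac{dP}{dN}=\prod_t\frac{dP_t}{dN_t}(Y_t).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
The right-hand side of \eqref{P1} is $\E_{P^1}[S^*(c)(X_T,D_T)]$. Property \eqref{P2} follows from $(q-\lambda p)^+=\lambda(p-q/\lambda)^++q-\lambda p$. Property \eqref{P3} is Jensen's inequality, and \eqref{P4} follows by integrating successively, using jointly measurable versions of the densities.
\end{proof}

We now introduce the weak problem to which our numeraires will lead. Let $\K$ be the set of all laws of
\begin{equation}\label{eq:K}
 \Big(\frac{dR(B+x^0)}{dR(B+z)},\ \frac{dR(B+x^1)}{dR(B+z)}\Big)\quad\text{under }R(B+z),
\end{equation}
where $R\in\cR$, $z$ is a record and $B$ consists of $b-1$ records. We call a law $\pi$ on $\R_+^2$ \emph{dominated} if $\int v\,d\pi\le\sup_{\kappa\in\K}\int v\,d\kappa$ for all convex Lipschitz $v$. Such a law has barycenter $\one:=(1,1)$. By monotone convergence the inequality extends to all convex $v:\R^2\to\R_+$. A sequence $L_t=(L^0_t,L^1_t)$, adapted to some filtration $(\F_t)_{t\ge0}$, is \emph{admissible} if $\law(L_t|\F_{t-1})$ is a.s.\ dominated for each $t\ge1$.

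\begin{remark}\label{rem:dom}
We will meet dominated laws in two ways.
\begin{enumerate}[label=(\alph*)]
\item A convex combination of random vectors with laws in $\K$ has a dominated law, by Jensen's inequality.
\item If $R(B+z)$ in \eqref{eq:K} is replaced by a finite mixture $\bar R$ of such probabilities, with $R$ and $B$ fixed, then the resulting law $\pi$ is dominated. Indeed, with $R^i:=R(B+x^i)$,
\[ \int v\,d\pi=\int S^*(v)\Big(\frac{dR^0}{dR^1},\frac{d\bar R}{dR^1}\Big)\,dR^1, \]
and this is convex in $\bar R$.
\end{enumerate}
\end{remark}

For convex Lipschitz $v$ on $\R^2_+$ and a cost $c$ define
\[
 Gv(s):=\sup_{\kappa\in\K}\int v(s+\ell)\,\kappa(d\ell),\qquad V_{T,r}(c):=\frac{G^Tc(r\one)}{T+r}.
\]

\begin{lemma}\label{lem:DP}
For $s\in\R^2_+$, the supremum of $\E[c(s+L_1+\dots+L_T)]$ over all admissible sequences is $G^Tc(s)$. It is approached by sequences for which $\law(L_t|\F_{t-1})$ lies in $\K$ and is a countably valued Borel function of $L_1+\dots+L_{t-1}$.
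\end{lemma}

\begin{proof}
The operator $G$ preserves convexity and the Lipschitz constant. For an admissible sequence, $G^{T-t}c(s+L_1+\dots+L_t)$ is therefore a supermartingale, which gives the upper bound. For the converse, partition $\R^2_+$ into squares of side $\eta$. For each $t$ and each square choose a $\kappa$ which attains the supremum in $G(G^{T-t}c)$ up to $\eta$ at one point of the square. It then does so up to $O(\eta)$ on the whole square. Using these laws loses $O(T\eta)$ in total.
\end{proof}

For $c_\lambda$ the recursion is one-dimensional. We have $G^tc_\lambda(p,q)=v_t(p-\lambda q)$, where
\begin{equation}\label{eq:rec}
 v_0(s):=s^+,\qquad v_t(s):=\sup_{\kappa\in\K}\int v_{t-1}(s+\ell^0-\lambda\ell^1)\,\kappa(d\ell),\quad s\in\R.
\end{equation}

\section{Shuffling with a spare record}\label{sec:spare}

\subsection{The exact privacy profile}

We call $\cR$ \emph{full} if there is a record $z_*$ such that every $\kappa\in\K$ arises in \eqref{eq:K} with $z=z_*$ and with $B$ consisting of copies of $z_*$. Both classes in Section \ref{sec:classes} are full.

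\begin{theorem}\label{thm:exact}
Let $c$ be a cost.
\begin{enumerate}[label=(\roman*)]
\item If $n>bT$, then $c(P^0,P^1)\le V_{T,r}(c)$ for every shuffled mechanism and all $z_1,\dots,z_{n-1}$.
\item If $\cR$ is full, $n\ge bT$ and $z_1=\dots=z_{n-1}=z_*$, then the supremum of $c(P^0,P^1)$ over all shuffled mechanisms is $V_{T,r}(c)$.
\end{enumerate}
In particular, if $\cR$ is full and $n>bT$, then for all $\lambda>0$
\begin{equation}\label{eq:exact}
 \delta(\lambda)=\frac bn\,v_T\big(r(1-\lambda)\big).
\end{equation}
\end{theorem}

Consider next $m$ passes over the data. Each pass uses a fresh permutation, and the randomizers may depend on all earlier outputs. Put $c^{p,q}(s):=c(ps^0,qs^1)$ and $\cE c(p,q):=V_{T,r}(c^{p,q})$.

\begin{corollary}\label{cor:passes}
The operator $\cE$ maps costs to costs. If $\cR$ is full and $n>bT$, the privacy profile of $m$ passes is $\cE^mc_\lambda(1,1)$.
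\end{corollary}

\subsection{DP-SGD and locally private randomizers}\label{sec:classes}

We model DP-SGD as in \cite{Ch24}. Fix $\sigma>0$ and $d\ge2$. There is a null record $\bot$, and there are at least two other records. The \emph{Gaussian class} consists of the randomizers
\[ R(B)=\cN\Big(\sum_{w\in B}\psi(w),\ \sigma^2\,{\rm Id}\Big), \]
where $\psi$ is any map from records to the unit ball of $\R^d$ with $\psi(\bot)=0$. One thinks of $\psi$ as the clipped gradient. We take $x^0\neq\bot$ and $x^1=\bot$. The reversed pair is covered by \eqref{P2}.

For $\rho\in[-1,1]$ let $\kappa_\rho$ be the lognormal law with barycenter $\one$ whose logarithm has covariance
\[ \frac1{\sigma^2}\begin{pmatrix}2-2\rho&1-\rho\\1-\rho&1\end{pmatrix}. \]

\begin{proposition}\label{prop:gauss}
The Gaussian class is full, and $\K$ can be replaced by $\{\kappa_\rho:\rho\in[-1,1]\}$ in the definition of $G$ and in \eqref{eq:rec}.
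\end{proposition}

So in the worst case the other records share one gradient, and the only quantity to be controlled is the angle between this gradient and that of $x^0$. For $n=bT$, the constant choice $\rho=-1$ gives the pair
\[
 \bar P^0:=\frac1T\sum_{t=1}^T\cN(2e_t,\sigma^2\,{\rm Id}),\qquad \bar P^1:=\frac1T\sum_{t=1}^T\cN(e_t,\sigma^2\,{\rm Id})
\]
on $\R^T$. This is the pair which Chua et al.\ \cite{Ch24} conjectured to be the worst case.

\begin{proposition}\label{prop:false}
Consider the Gaussian class with $n=bT$ and $T\ge2$. For every $\sigma,\lambda>0$ there are records and a shuffled mechanism with $H_\lambda(P^0,P^1)>H_\lambda(\bar P^0,\bar P^1)$. The same holds with both pairs reversed.
\end{proposition}

Our second example is the \emph{locally private class}. Here $b=1$, there are at least three records, $x^0\ne x^1$, and $\alpha=e^{\eps_0}>1$ is given. The class consists of all $R$ with $R(w)\le\alpha R(w')$ for all records $w,w'$.

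\begin{proposition}\label{prop:ldp}
The locally private class is full, and $\K$ can be replaced by the five laws with barycenter $\one$ and supports
\begin{gather*}
 \{(\alpha,1),(\tfrac1\alpha,1)\},\qquad\{(1,\alpha),(1,\tfrac1\alpha)\},\qquad\{(\alpha,\alpha),(\tfrac1\alpha,\tfrac1\alpha)\},\\
 \{(\alpha,1),(1,\alpha),(\tfrac1\alpha,\tfrac1\alpha)\},\qquad\{(\tfrac1\alpha,1),(1,\tfrac1\alpha),(\alpha,\alpha)\}.
\end{gather*}
The weights are proportional to $(1,\alpha)$ in the first three cases, and to $(1,1,\alpha)$ and $(\alpha,\alpha,1)$ in the last two.
\end{proposition}

\subsection{Proofs}

\begin{proof}[Proof of Theorem \ref{thm:exact}]
(i) Put $z_1,\dots,z_{n-1}$ into the slots $1,\dots,n-1$ in uniformly random order, and call this the \emph{arrangement}. Put $x^i$ into slot $n$, and then exchange the contents of slot $n$ and of an independent uniform slot $J\in\{1,\dots,n\}$. The resulting order is uniform. Since $n>bT$, the record which ends up in slot $n$ is never used.

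By \eqref{P3} we may add the arrangement to the output. We keep the notation $P^i$ for the enlarged laws. Let $N$ be the joint law of the arrangement and the output when no exchange is made. Let $\F_t$ be generated by the arrangement and $Y_1,\dots,Y_t$. For $j\in I_t$, write the $t$-th batch of the arrangement as $B+w_j$, where $w_j$ is the record in slot $j$, and put
\begin{equation}\label{eq:ell}
 \ell_j(w):=\frac{dR_t(B+w)}{dR_t(B+w_j)}(Y_t).
\end{equation}
If $J=j\in I_t$, the exchange alters only the $t$-th kernel. If $J>bT$, it alters none. Hence \eqref{P4} gives
\begin{equation}\label{eq:sum}
 \frac{dP^i}{dN}=\frac1n\Big(n-bT+\sum_{j\le bT}\ell_j(x^i)\Big)=\frac{r+\sum_tL^i_t}{T+r},\qquad L_t^i:=\frac1b\sum_{j\in I_t}\ell_j(x^i).
\end{equation}
Under $N$ the sequence $(L_t)$ is admissible by Remark \ref{rem:dom}(a). The claim follows from \eqref{P1} and Lemma \ref{lem:DP}.

(ii) Let $N$ be the law of the output when every batch consists of copies of $z_*$. Then \eqref{eq:sum} holds without revealing anything, also when $n=bT$. Here $L_t$ is a function of $Y_1,\dots,Y_t$, and its conditional law is the law \eqref{eq:K} belonging to $R_t$ and $z_*$. By fullness, every sequence as in the second part of Lemma \ref{lem:DP} is realized by a mechanism. We conclude with \eqref{P1}.
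\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:passes}]
By Lemma \ref{lem:DP}, $\cE c$ is a supremum of functions $(p,q)\mapsto\E[c(pA^0,qA^1)]$ with $A^i\geq0$ and $\E[A^i]=1$. These functions are convex, homogeneous and uniformly Lipschitz, so $\cE c$ is a cost.

Let $P^i_m$ be the law of the first $m$ passes and $X:=dP^0_{m-1}/dP^1_{m-1}$. Given the first $m-1$ passes, the last one is a shuffled mechanism with some output laws $\tilde P^0,\tilde P^1$. By \eqref{P4} and Theorem \ref{thm:exact}(i),
\[
 c(P^0_m,P^1_m)=\E_{P^1_{m-1}}\big[c^{X,1}(\tilde P^0,\tilde P^1)\big]\le\E_{P^1_{m-1}}[\cE c(X,1)]=(\cE c)(P^0_{m-1},P^1_{m-1}).
\]
Now let all $z_j$ equal $z_*$. The maps $x\mapsto c^{x,1}(\tilde P^0,\tilde P^1)$ are uniformly Lipschitz. Partition $\R_+$ into short intervals and choose the last pass by Theorem \ref{thm:exact}(ii), according to the interval containing $X$. This brings the two sides arbitrarily close. Induction on $m$ finishes the proof.
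\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gauss}]
With $\xi:=\psi(x^0)$, $\zeta:=\psi(z)$ and a standard Gaussian vector $\Gamma$, the pair in \eqref{eq:K} has the law of
\[
 \Big(\exp\Big(\frac{\langle\xi-\zeta,\Gamma\rangle}\sigma-\frac{|\xi-\zeta|^2}{2\sigma^2}\Big),\ \exp\Big(-\frac{\langle\zeta,\Gamma\rangle}\sigma-\frac{|\zeta|^2}{2\sigma^2}\Big)\Big).
\]
This law does not depend on $B$. Any record $z_*\notin\{x^0,\bot\}$ can be assigned any $\zeta$, so the class is full. For unit vectors we obtain $\kappa_\rho$ with $\rho=\langle\xi,\zeta\rangle$, and every $\rho\in[-1,1]$ occurs.

In general, use two new coordinates, one for $\xi$ and one for $\zeta$, to extend both to unit vectors. This multiplies the pair, coordinate by coordinate, by an independent vector with mean $\one$. By Jensen's inequality the integral of a convex function does not decrease.
\end{proof}

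\begin{proof}[Proof of Proposition \ref{prop:false}]
Let all $z_j$ equal $z_*$ and use only one coordinate of $\R^d$. Take $\psi(x^0)=1$ and $\psi(z_*)=\zeta\in\{-1,1\}$. If $\zeta=-1$ in every step, then $(P^0,P^1)$ is a translate of $(\bar P^0,\bar P^1)$. We keep this choice for $t<T$ and put $s:=\sum_{t<T}(L^0_t-\lambda L^1_t)$. The event $\{s>0\}$ has positive probability under $N$.

Let $\varphi_a$ be the density of $\cN(a,\sigma^2)$. By \eqref{P1} and \eqref{eq:sum},
\[ H_\lambda(P^0,P^1)=\frac1T\,\E_N\Big[\int(s\varphi_\zeta+\varphi_1-\lambda\varphi_0)^+\,dy\Big], \]
where $\zeta$ is the value used in the last step and may depend on $s$. For $s>0$ the integrand is $(sf_\zeta+f_1)^+$, where $f_a:=\varphi_a-\frac\lambda{1+s}\varphi_0$. We have $f_1>0>f_{-1}$ near $+\infty$, and $f_{-1}(y)=f_1(-y)$. Therefore
\[ \int(sf_{-1}+f_1)^+<s\int f_{-1}^++\int f_1^+=\int(sf_1+f_1)^+. \]
Switching to $\zeta=1$ on $\{s>0\}$ thus strictly increases $H_\lambda$. For the reversed pairs apply this with $1/\lambda$ and use \eqref{P2}.
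\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ldp}]
Each $\kappa\in\K$ has barycenter $\one$ and lives on the hexagon where $\ell^0$, $\ell^1$ and $\ell^0/\ell^1$ belong to $[1/\alpha,\alpha]$. Conversely, any such $\kappa$ arises from $R(x^i):=\ell^i\kappa$ and $R(z):=\kappa$ for all other $z$. So the class is full.

Splitting each point into vertices of the hexagon does not decrease the integral of a convex function. It therefore suffices to consider the extreme points among the laws on the six vertices with barycenter $\one$. Their supports are affinely independent and contain $\one$ in the relative interior of their convex hull. The three main diagonals pass through $\one$, which gives the first three laws. A triangle with $\one$ in its interior must use one vertex of each main diagonal. Its vertices cannot be consecutive, since it would then lie on one side of a main diagonal. This leaves the two alternating triangles.
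\end{proof}

\section{Shuffling without a spare record}\label{sec:nospare}

\subsection{Large batches and many batches}

If $n=bT$, the record displaced by $x^i$ has to go into a slot which is used. We control its effect through
\[ M_q:=\sup_{R,B,w,z}\Big\|\frac{dR(B+w)}{dR(B+z)}\Big\|_{L^q(R(B+z))}. \]
For the Gaussian class $M_q=e^{2(q-1)/\sigma^2}$, and for the locally private class $M_q\le\alpha$. We abbreviate $V_k(\lambda):=v_k(0)/k$. If $n=bT$ and the class is full, Theorem \ref{thm:exact}(ii) gives $\delta(\lambda)\ge V_T(\lambda)$.

\begin{theorem}\label{thm:batches}
Let $n=bT$ and $T\ge2$. Then for all $\lambda>0$
\begin{equation}\label{eq:b1}
 \delta(\lambda)\le V_T(\lambda)+\frac{(1+\lambda)M_2}{2\sqrt b}.
\end{equation}
Moreover, for all integers $1\le k<T$ and all $q\ge2$,
\begin{equation}\label{eq:b2}
 \delta(\lambda)\le V_k(\lambda)+(1+\lambda)\Big(\frac k{T-k}\Big)^{q-1}\Big(2M_q\sqrt{q/b}\Big)^q.
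\end{equation}
\end{theorem}

For the Gaussian class neither $V_k$ nor $M_q$ depends on $b$, so $\delta(\lambda)\to V_T(\lambda)$ as $b\to\infty$. If one accepts $k<T$ in place of $T$, the error decays faster than any power of $b$.

When the number of batches grows, a single number describes the class:
\[ \chi:=\sup_{\kappa\in\K}\int(\ell^0-\ell^1)^2\,\kappa(d\ell). \]

\begin{theorem}\label{thm:constant}
Assume that $\chi>0$, that $M_q<\infty$ for all $q$, and that $\cR$ is full or $b=1$. Let $n\to\infty$ and $T=\lfloor n/b\rfloor$. Then for every $a>0$
\begin{equation}\label{eq:md}
 \delta\Big(\exp\big(a\sqrt{(\log T)/T}\,\big)\Big)=T^{-\frac12-\frac{a^2}{2\chi}+o(1)}.
\end{equation}
Consequently, for $\gamma>1/2$ the least $\eps$ with $\delta(e^\eps)\le T^{-\gamma}$ satisfies
\[ \eps=(1+o(1))\sqrt{\frac{(2\gamma-1)\,\chi\log T}T}. \]
\end{theorem}

\begin{example}
Under $\kappa_\rho$ the second moment of $\ell^0-\ell^1$ is $(e^{(1-\rho)/\sigma^2}-1)^2+e^{1/\sigma^2}-1$. For DP-SGD we thus find
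\[ \chi=(e^{2/\sigma^2}-1)^2+e^{1/\sigma^2}-1, \]
attained at $\rho=-1$. So the pair of \cite{Ch24} does give the correct leading constant.

For the locally private class, evaluating the five laws of Proposition \ref{prop:ldp} gives
\[ \chi=(\alpha-1)^2\max\Big\{\frac1\alpha,\ \frac2{\alpha+2}\Big\}. \]
To leading order the worst randomizer is binary randomized response if $\eps_0\le\log2$, and ternary randomized response if $\eps_0\ge\log 2$.
\end{example}

\subsection{Proofs}

We use three known results. First, martingale differences satisfy
\begin{equation}\label{eq:rio}
 \Big\|\sum_kd_k\Big\|_q^2\le(q-1)\sum_k\|d_k\|_q^2,\qquad q\ge2,
\end{equation}
see \cite{Ri09}. Second, the sum of a sample drawn without replacement is smaller in convex order than the sum of a sample drawn with replacement \cite[Theorem 4]{Ho63}. Let $\bar U$ be the mean of $m$ draws without replacement from a centered finite population whose $q$-th absolute moment is $\mu_q$. Together with \eqref{eq:rio} we obtain
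\begin{equation}\label{eq:sample}
 \E|\bar U|^q\le\Big(\frac{q-1}m\Big)^{q/2}\mu_q.
\end{equation}
Third, let $U_t$ be i.i.d.\ and centered, with variance $\tau^2>0$ and all moments finite. By \cite{RuSe65}, for each $a>0$,
\begin{equation}\label{eq:rs}
 \PP\big(U_1+\dots+U_T>a\sqrt{T\log T}\big)=T^{-a^2/(2\tau^2)+o(1)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:batches}]
Arrange $z_1,\dots,z_{n-1}$ uniformly in the slots $2,\dots,n$. Let $w_j$ be the record in slot $j$ and $B':=\{w_2,\dots,w_b\}$. Put $x^i$ into slot $1$ and exchange the contents of slot $1$ and of an independent uniform slot $J$. We again reveal the arrangement and define $\F_t$ as before.

Under the numeraire $N$, the first output has conditional law
\[ \bar R:=\frac1{n-b}\sum_{j>b}R_1(B'+w_j), \]
and the later batches are those of the arrangement. Put $\ell_1(w):=\frac{dR_1(B'+w)}{d\bar R}(Y_1)$ and define $\ell_j$ for $j>b$ by \eqref{eq:ell}. By \eqref{P4},
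\[
 \frac{dP^i}{dN}=\frac1n\Big(b\,\ell_1(x^i)+\sum_{j>b}\ell_1(w_j)\ell_j(x^i)\Big)=\frac1T\sum_{t=1}^TW_tL^i_t,
\]
where $W_1:=1$, $L_1^i:=\ell_1(x^i)$ and, for $t\ge2$,
\[
 W_t:=\frac1b\sum_{j\in I_t}\ell_1(w_j),\qquad L^i_t:=\frac1{bW_t}\sum_{j\in I_t}\ell_1(w_j)\ell_j(x^i).
\]
The weights $W_t$ are $\F_1$-measurable and sum to $T$. The sequence $(L_t)$ is admissible by Remark \ref{rem:dom}, using (b) for $t=1$ and (a) for $t\ge2$. All expectations below refer to $N$.

Let $1\le k\le T$ and $h:=T/k\geq1$. Truncate the weights at $h$ and distribute the excess among the indices $t\ge2$ in proportion to $(h-W_t)^+$. This gives $\F_1$-measurable weights $\tilde W_t\in[0,h]$ with $\tilde W_1=1$ and $\sum_t\tilde W_t=T$. The positive parts and the negative parts of $W_t-\tilde W_t$ each sum to $\sum_{t\ge2}(W_t-h)^+$. As $\E[L_t|\F_1]=\one$ for $t\ge2$, we obtain
\begin{equation}\label{eq:cut}
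 H_\lambda(P^0,P^1)\le\E\Big[c_\lambda\Big(\frac1T\sum_t\tilde W_tL_t\Big)\Big]+(1+\lambda)\max_{t\ge2}\E(W_t-h)^+.
\end{equation}

Cut $[0,k)$ into consecutive half-open intervals of lengths $\tilde W_1/h,\dots,\tilde W_T/h$. Let $U$ be uniform on $[0,1)$ and independent of $\F_T$. Let $\Theta$ be the set of those $t$ whose interval meets $U+\mathbb Z$. Then $|\Theta|=k$, and $t\in\Theta$ has conditional probability $\tilde W_t/h$ given $\F_T$. By Jensen's inequality, the first term in \eqref{eq:cut} is at most $\frac1k\E[c_\lambda(\sum_{t\in\Theta}L_t)]$. Applying Lemma \ref{lem:DP} conditionally on $\F_1$ and $U$ gives
\[
 \E\Big[c_\lambda\Big(\sum_{t\in\Theta}L_t\Big)\,\Big|\,\F_1,U\Big]\le\begin{cases}G^{k-1}c_\lambda(L_1)&\text{if }1\in\Theta,\\ G^kc_\lambda(0)&\text{if }1\notin\Theta.\end{cases}
\]
The event $\{1\in\Theta\}=\{U<1/h\}$ is independent of $L_1$, and $\E[G^{k-1}c_\lambda(L_1)]\le G^kc_\lambda(0)$. So the first term in \eqref{eq:cut} is at most $V_k(\lambda)$.

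It remains to estimate the weights. The law $\bar R$ does not depend on the order of $(w_j)_{j>b}$. Given $B'$ and $Y_1$, the weight $W_t$ is therefore the mean of $b$ draws without replacement from the population $(\ell_1(w_j))_{j>b}$, which has mean one. Convexity of $y\mapsto y^{1-q}$ gives $\E[\ell_1(w_j)^q|\F_0]\le M_q^q$. Since $M_q\ge1$, \eqref{eq:sample} yields
\[ \|W_t-1\|_2\le M_2/\sqrt b,\qquad\|W_t-1\|_q\le2M_q\sqrt{q/b}. \]
For $k=T$ we use $\E(W_t-1)^+=\frac12\E|W_t-1|$ and get \eqref{eq:b1}. For $k<T$ we use $(W_t-h)^+\le(h-1)^{1-q}|W_t-1|^q$ and get \eqref{eq:b2}.
\end{proof}

For fixed $b$ these weights do not concentrate. The remedy is to send the displaced record to a random earlier batch, so that the averaging takes place over time.

\begin{lemma}\label{lem:chain}
Let $n=bT$, $T\ge2$, and assume that $M_q<\infty$ for all $q$. For every shuffled mechanism and all $z_1,\dots,z_{n-1}$ there are an admissible sequence $(L_t)$ and $\F_{t-1}$-measurable weights $W_t$ such that, for all $\lambda>0$ and $q\geq2$,
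\[
 H_\lambda(P^0,P^1)\le\E\Big[c_\lambda\Big(\frac1T\sum_{t=1}^TW_tL_t\Big)\Big],\qquad\|W_t-1\|_q\le\frac{C_q}{\sqrt t}.
\]
Here $C_q$ depends only on $q$ and $M_q$.
\end{lemma}

\begin{proof}
Arrange $z_1,\dots,z_{n-1}$ uniformly into groups $B_1',\dots,B'_T$ of size $b-1$ and single records $w_2,\dots,w_T$. Independently, draw $J$ uniformly from $\{1,\dots,T\}$. If $J\ge3$, draw also $K$ uniformly from $\{2,\dots,J-1\}$. We complete $B_J'$ by $x^i$. If $J=2$, we complete $B_1'$ by $w_2$. If $J\ge3$, we complete $B_K'$ by $w_J$ and $B_1'$ by $w_K$. Every other $B_t'$ is completed by $w_t$. Given $J$ and $K$, the records $z_j$ are spread uniformly over the places not taken by $x^i$. So the batches have the correct joint law.

Reveal the arrangement, but not $J$ and $K$. Under the numeraire, $Y_1$ is drawn from $\frac1{T-1}\sum_{k=2}^TR_1(B_1'+w_k)$, and $Y_t$ is drawn from $R_t(B_t'+w_t)$ for $t\ge2$. Let $\ell_t(w)$ be the density of $R_t(B'_t+w)$ with respect to the $t$-th of these kernels, evaluated at $Y_t$. By \eqref{P4}, $dP^i/dN=\frac1T\sum_tW_tL_t^i$, where $L^i_t:=\ell_t(x^i)$ and
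\[
 W_1:=1,\qquad W_2:=\ell_1(w_2),\qquad W_t:=\frac1{t-2}\sum_{k=2}^{t-1}\ell_1(w_k)\ell_k(w_t)\quad(t\ge3).
\]
The sequence $(L_t)$ is admissible by Remark \ref{rem:dom}(b). The first claim thus follows from \eqref{P1} and \eqref{P3}.

The second claim is clear for $t\le2$. For $t\ge3$ we write
\[
 W_t-1=\frac1{t-2}\sum_{k=2}^{t-1}\big(\ell_1(w_k)-1\big)+\frac1{t-2}\sum_{k=2}^{t-1}\ell_1(w_k)\big(\ell_k(w_t)-1\big).
\]
Given the groups and $Y_1$, the first term is the mean of $t-2$ draws without replacement from a centered population. By \eqref{eq:sample} its $L^q$-norm is at most $2M_q\sqrt{q/(t-2)}$. The second sum consists of martingale differences with $L^q$-norm at most $2M_q^2$, so \eqref{eq:rio} bounds the second term by $2M_q^2\sqrt{q/(t-2)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
Let $\lambda$ be the argument of $\delta$ in \eqref{eq:md} and put $\eta:=\lambda-1$, so that $\eta\sim a\sqrt{(\log T)/T}$. All estimates in the proof of the upper bound are uniform in the mechanism and the records.

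Take $(L_t)$ from \eqref{eq:sum} if $r>0$ and from Lemma \ref{lem:chain} if $r=0$. Put
\[ \xi_t:=(L^0_t-L^1_t)-\eta(L^1_t-1). \]
By admissibility these are martingale differences. Their conditional moments of every order are bounded, and their conditional variance is at most $(\sqrt\chi+\eta M_2)^2=\chi+o(1)$. As $L_t^0-\lambda L^1_t=\xi_t-\eta$, we have
\[ H_\lambda(P^0,P^1)\le\E(\Sigma+\Delta-\eta)^+,\qquad\Sigma:=\frac1{T+r}\sum_t\xi_t. \]
Here $\Delta:=0$ if $r>0$, and otherwise
\[ \Delta:=\frac1T\sum_t(W_t-1)\xi_t-\frac\eta T\sum_t(W_t-1). \]
Apply \eqref{eq:rio} to the first sum and the triangle inequality to the second. This gives $\|\Delta\|_q=O(\sqrt{\log T}/T)$ for every $q$. Likewise $\|\Sigma\|_q=O(T^{-1/2})$. By Markov's inequality, the probabilities of $\{\Delta>T^{-3/4}\}$ and $\{\max_t\xi_t>T^{1/4}\}$ decay faster than any power of $T$.

Let $\xi_t':=\min\{\xi_t,T^{1/4}\}$ and $\theta:=\eta/\chi$, so that $\theta T^{1/4}\to0$. From $e^x\le1+x+\frac12x^2e^{x^+}$ we get
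\[ \E\big[e^{\theta\xi'_t}\,|\,\F_{t-1}\big]\le\exp\big(\tfrac12\theta^2(\chi+o(1))\big). \]
Consequently
\[
 \PP\Big(\sum_t\xi_t'>T(\eta-T^{-3/4})\Big)\le\exp\Big(-(1+o(1))\frac{T\eta^2}{2\chi}\Big),
\]
and hence $\PP(\Sigma+\Delta>\eta)\le T^{-a^2/(2\chi)+o(1)}$. H\"older's inequality gives
\[ \E(\Sigma+\Delta-\eta)^+\le\|\Sigma+\Delta\|_q\,\PP(\Sigma+\Delta>\eta)^{1-1/q}. \]
Since $q$ is arbitrary, this proves the upper bound in \eqref{eq:md}.

For the lower bound fix $\beta>0$ and a law $\kappa\in\K$ with $\tau^2:=\int(\ell^0-\ell^1)^2\,d\kappa>0$. As $\cR$ is full or $b=1$, we can realize $\kappa$ in every step with identical records $z_j$. Then \eqref{eq:sum} holds with i.i.d.\ $L_t\sim\kappa$, and nothing has to be revealed. Writing $A^i:=dP^i/dN$, we have $A^0-\lambda A^1=(A^0-A^1)-\eta A^1$. Therefore
\[
 \delta(\lambda)\ge\beta\eta\,\Big(N\big(A^0-A^1>(1+2\beta)\eta\big)-N\big(A^1>1+\beta\big)\Big).
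\]
By \eqref{eq:rs} the first probability is at least $T^{-(1+3\beta)^2a^2/(2\tau^2)+o(1)}$. By \eqref{eq:rio} the second one decays faster than any power of $T$. Letting $\beta\to0$ and $\tau^2\to\chi$ proves \eqref{eq:md}. The last assertion follows because $\delta$ is nonincreasing.
\end{proof}

\section{The clone bound}\label{sec:clone}

We return to the locally private class, now with $T=n$. Put $p:=1/(\alpha+1)$. Let $\mathsf M_n$ be the law of the sum of $n$ independent vectors which equal $(1,0)$ and $(0,1)$ with probability $p$ each, and $(0,0)$ otherwise. The pair proposed in \cite{FeMcTa23} is
\begin{align*}
 Q^0(k,l)&:=\alpha p\,\mathsf M_{n-1}(k-1,l)+p\,\mathsf M_{n-1}(k,l-1),\\
 Q^1(k,l)&:=p\,\mathsf M_{n-1}(k-1,l)+\alpha p\,\mathsf M_{n-1}(k,l-1).
\end{align*}
It describes one binary randomized response hidden among $n-1$ other users, each of whom sends a fair bit with probability $2p$.

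\begin{theorem}\label{thm:clone}
For the locally private class with $T=n$ we have $\delta(\lambda)\le H_\lambda(Q^0,Q^1)$ for all $\lambda>0$.
\end{theorem}

By Blackwell's theorem for pairs of laws \cite{Bl53}, an inequality between $H_\lambda$ for all $\lambda$ is equivalent to the existence of a Markov kernel mapping one pair to the other. So for every mechanism and all records, a single kernel sends $Q^0$ to $P^0$ and $Q^1$ to $P^1$. The bound therefore extends to R\'enyi divergences and to compositions. The argument in \cite{FeMcTa23} constructs such a kernel from one decomposition of the randomizers. We use a different decomposition for each strike.

Fix $\lambda\in(1/\alpha,\alpha)$ and put $u_+:=\alpha-\lambda$ and $u_-:=\alpha\lambda-1$. Both numbers are positive, and $p(u_+-u_-)=1-\lambda$.

\begin{lemma}\label{lem:clone}
For every mechanism and all records there is an adapted sequence $Z_1,\dots,Z_n$ with values in $\{u_+,0,-u_-\}$ such that
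\[ H_\lambda(P^0,P^1)\le\frac1n\,\E(Z_1+\dots+Z_n)^+. \]
Given the past, $Z_t$ has mean $1-\lambda$ and takes each of the values $u_+$ and $-u_-$ with probability at most $p$.
\end{lemma}

\begin{proof}
Let $f_t(w)$ be the density of $R_t(w)$ with respect to $\nu_t:=R_t(x^0)$. Only finitely many records are involved, so we may assume that $f_t(w)\le\alpha f_t(w')$ everywhere. Put
\[ g_t:=f_t(x^0)-\lambda f_t(x^1),\qquad h_t:=\frac{g_t^+}{u_+}+\frac{g_t^-}{u_-}. \]
For every record $w$,
\[
 g_t\le\Big(1-\frac\lambda\alpha\Big)f_t(x^0)\le u_+f_t(w),\qquad-g_t\le\Big(\lambda-\frac1\alpha\Big)f_t(x^1)\le u_-f_t(w).
\]
Since $g_t^+g_t^-=0$, this shows $h_t\le f_t(w)$. The functions $e_{t,i}:=f_t(z_i)-h_t$ are thus nonnegative, and each has integral $1-\int h_t\,d\nu_t$.

We define a law $N$ of labelled outputs step by step. Let $U_t\subseteq\{1,\dots,n-1\}$ be the set of labels not used before time $t$. The output $Y_t$ is drawn with label $*$ from the density $h_t$, and with label $i\in U_t$ from the density $e_{t,i}/|U_t|$. If $U_t$ is empty, the remaining mass $f_t(x^0)-h_t$ receives the label $0$. This can happen only if $t=n$ and no $*$ has occurred. Put $Z_t:=(g_t/h_t)(Y_t)$ if the label is $*$, and $Z_t:=0$ otherwise. We claim that for all measurable $A$
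\begin{equation}\label{eq:signed}
 P^0(A)-\lambda P^1(A)=\frac1n\,\E_N\Big[1_A(Y_1,\dots,Y_n)\sum_jZ_j\Big].
\end{equation}

With respect to the law built from the kernels $\nu_t$, the left-hand side has density
\[ \frac1{n!}\sum_{j=1}^n\sum_\tau g_j\prod_{t\ne j}\big(h_t+e_{t,\tau(t)}\big), \]
where $\tau$ runs over the bijections from $\{1,\dots,n\}\setminus\{j\}$ to $\{1,\dots,n-1\}$. Expand the products. For a set of times $C\not\ni j$ and an injection $\iota:C\to\{1,\dots,n-1\}$, the term
\[ g_j\prod_{t\in C}e_{t,\iota(t)}\prod_{t\notin C\cup\{j\}}h_t \]
appears with coefficient $(n-1-|C|)!/n!$. On the right-hand side of \eqref{eq:signed}, the same term comes from $Z_j$ and the labels $\iota$ on $C$ and $*$ elsewhere. Its coefficient there is $\frac1n\prod_{t\in C}|U_t|^{-1}=(n-1-|C|)!/n!$. Label sequences without $*$ contribute nothing. This proves \eqref{eq:signed} and with it the bound on $H_\lambda$.

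Given the past, $Z_t$ equals $\pm u_\pm$ with probability $p_\pm:=\int g_t^\pm\,d\nu_t/u_\pm$. Its mean is therefore $\int g_t\,d\nu_t=1-\lambda$. Let $a_i$ be the probability of $\{g_t>0\}$ under $R_t(x^i)$. Then $a_0\le\alpha a_1$ and $1-a_1\le\alpha(1-a_0)$, so that
\[
 (\alpha^2-1)\,u_+p_+=(\alpha^2-1)(a_0-\lambda a_1)=u_-(a_0-\alpha a_1)+u_+(\alpha a_0-a_1)\le u_+(\alpha-1).
\]
Hence $p_+\le p$. Finally, $u_+p_+-u_-p_-=p(u_+-u_-)$ gives $p_-\le p$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:clone}]
We have $P^1/\alpha\le P^0\le\alpha P^1$. For $\lambda\notin(1/\alpha,\alpha)$ this gives $H_\lambda(P^0,P^1)=(1-\lambda)^+$, which is the least possible value for any pair.

Otherwise take $(Z_t)$ from Lemma \ref{lem:clone}. Let $Z_t^*$ be i.i.d., equal to $u_+$ and to $-u_-$ with probability $p$ each, and to $0$ otherwise. For convex $\phi$ we have $\E[\phi(Z_t)|\F_{t-1}]\le\E[\phi(Z_t^*)]$. Indeed, the means agree, so we may subtract a supporting line and assume $\phi\ge\phi(0)=0$. The inequality then follows from $p_\pm\le p$. Replacing $Z_n,\dots,Z_1$ one at a time, we obtain
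\[
 H_\lambda(P^0,P^1)\le\frac1n\,\E(Z_1^*+\dots+Z^*_n)^+=\sum_{k,l}\frac{(u_+k-u_-l)^+}n\,\mathsf M_n(k,l).
\]
From $p\,\mathsf M_{n-1}(k-1,l)=\frac kn\mathsf M_n(k,l)$ and its analogue in $l$ we get
\[ Q^0(k,l)-\lambda Q^1(k,l)=\frac{u_+k-u_-l}n\,\mathsf M_n(k,l). \]
So the last sum is $H_\lambda(Q^0,Q^1)$.
\end{proof}

\begin{example}\label{ex:three}
Let $n=T=3$, $\alpha=2$ and $\lambda=1$. Theorem \ref{thm:clone} gives $\delta(1)\le5/27$. Equality holds for binary randomized response when the two other records have opposite bits.

The recursion \eqref{eq:rec} gives a smaller value. The functions $\tilde v_t(s):=2v_t(s)-s$ are even, and Proposition \ref{prop:ldp} yields
\[
 \tilde v_1(s)=\max\Big\{|s|,\frac{2+|s|}3\Big\},\quad\tilde v_2(0)=\frac89,\quad\tilde v_2\Big(\frac12\Big)=1,\quad\tilde v_2(1)=\frac{11}9,\quad\tilde v_3(0)=\frac{29}{27}.
\]
Hence $V_3(1)=29/162<5/27$. The clone bound can thus be attained, and the assumption $n>bT$ cannot be dropped from Theorem \ref{thm:exact}(i).
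\end{example}

\begin{thebibliography}{99}\small

\bibitem{Ab16} M.~Abadi, A.~Chu, I.~Goodfellow, H.~B. McMahan, I.~Mironov, K.~Talwar, and L.~Zhang. Deep learning with differential privacy. In \emph{ACM CCS}, 2016.

\bibitem{BaBe19} B.~Balle, J.~Bell, A.~Gasc\'on, and K.~Nissim. The privacy blanket of the shuffle model. In \emph{CRYPTO}, 2019.

\bibitem{BaKa20} B.~Balle, P.~Kairouz, H.~B. McMahan, O.~Thakkar, and A.~Thakurta. Privacy amplification via random check-ins. In \emph{NeurIPS}, 2020.

\bibitem{BePaRi24} M.~Beiglb\"ock, G.~Pammer, and L.~Riess. Change of numeraire for weak martingale transport. arXiv:2406.07523, 2024.

\bibitem{Bl53} D.~Blackwell. Equivalent comparisons of experiments. \emph{Ann. Math. Statist.}, 24:265--272, 1953.

\bibitem{CaLaMa17} L.~Campi, I.~Laachir, and C.~Martini. Change of numeraire in the two-marginals martingale transport problem. \emph{Finance Stoch.}, 21:471--486, 2017.

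\bibitem{ChSm19} A.~Cheu, A.~Smith, J.~Ullman, D.~Zeber, and M.~Zhilyaev. Distributed differential privacy via shuffling. In \emph{EUROCRYPT}, 2019.

\bibitem{Ch24} L.~Chua, B.~Ghazi, P.~Kamath, R.~Kumar, P.~Manurangsi, A.~Sinha, and C.~Zhang. How private are DP-SGD implementations? In \emph{ICML}, 2024.

\bibitem{Ch25} L.~Chua et al. Balls-and-bins sampling for DP-SGD. In \emph{AISTATS}, 2025.

\bibitem{ErFe19} \'U.~Erlingsson, V.~Feldman, I.~Mironov, A.~Raghunathan, K.~Talwar, and A.~Thakurta. Amplification by shuffling: From local to central differential privacy via anonymity. In \emph{SODA}, 2019.

\bibitem{FeMcTa21} V.~Feldman, A.~McMillan, and K.~Talwar. Hiding among the clones: A simple and nearly optimal analysis of privacy amplification by shuffling. In \emph{FOCS}, 2021.

\bibitem{FeMcTa23} V.~Feldman, A.~McMillan, and K.~Talwar. Stronger privacy amplification by shuffling for R\'enyi and approximate differential privacy. In \emph{SODA}, 2023. Corrected version: arXiv:2208.04591.

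\bibitem{FeSh25} V.~Feldman and M.~Shenfeld. Privacy amplification by random allocation. Preprint, 2025.

\bibitem{Gi21} A.~M. Girgis, D.~Data, S.~Diggavi, A.~T. Suresh, and P.~Kairouz. On the R\'enyi differential privacy of the shuffle model. In \emph{ACM CCS}, 2021.

\bibitem{Ho63} W.~Hoeffding. Probability inequalities for sums of bounded random variables. \emph{J. Amer. Statist. Assoc.}, 58:13--30, 1963.

\bibitem{Ri09} E.~Rio. Moment inequalities for sums of dependent random variables under projective conditions. \emph{J. Theoret. Probab.}, 22:146--163, 2009.

\bibitem{RuSe65} H.~Rubin and J.~Sethuraman. Probabilities of moderate deviations. \emph{Sankhy\=a Ser. A}, 27:325--346, 1965.

\bibitem{Sh26} A.~Shvets. Universal shuffle asymptotics: Sharp privacy analysis in the Gaussian regime. Preprint, 2026.

\bibitem{SuChWa25} P.~Su, H.~Cheng, and P.~Wang. Decomposition-based optimal bounds for privacy amplification via shuffling. Preprint, 2025.

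\bibitem{TaLi26} S.~Takagi and S.~P. Liew. Analysis of shuffling beyond pure local differential privacy. Preprint, 2026.

\end{thebibliography}

\end{document}
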